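\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[T1]{fontenc}
\setlist[enumerate,1]{label={(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The free Ising state in higher rank]{The Free Ising State in Higher Rank Has No Glassy Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ising model on the product of a regular tree with an infinite unimodular transitive graph, and on the Bruhat--Tits building of a split simple group of rank at least two. We show that there is a finite threshold $\beta_*>\beta_c$ such that the free state is extremal for $\beta\leq\beta_*$ and is the average of the plus and minus states for $\beta>\beta_*$. In particular, this determines the decomposition of the free state on the branching planes of Newman and Wu for all couplings and all temperatures.
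\end{abstract}

\subjclass[2020]{82B20, 60K35, 20E42}
\maketitle

\section{Introduction}

Let $X$ be a transitive graph and consider the ferromagnetic Ising model on $X$ at inverse temperature $\beta>0$ without external field. Plus, minus and free boundary conditions produce Gibbs states $\mu^+_\beta$, $\mu^-_\beta$ and $\mu_\beta$. The first two are extremal, and they differ above a critical value $\beta_c$. The subject of this paper is the decomposition of the \emph{free state} $\mu_\beta$ into extremal states.

If $X$ is amenable, then $\mu_\beta=\frac12(\mu^+_\beta+\mu^-_\beta)$ \cite{Bod06,Rao20}. On the $(q+1)$-regular tree $T$ with $q\geq 2$ the picture is very different. There, with unit couplings, $\mu_\beta$ is extremal exactly when $\tanh\beta\leq q^{-1/2}$ \cite{BRZ95,Iof96}. At all lower temperatures it is \emph{glassy}, meaning that it has uncountably many extremal components \cite{GMRS20,JL26}. Newman and Wu \cite{NW90} studied the \emph{branching plane} $T\times\Z$, which has features of both. They found a low temperature regime in which $\mu_\beta$ is the average of $\mu_\beta^\pm$ and, for suitable parameters, an intermediate regime in which it is not. To our knowledge it has remained open what the free state is in between. Is it extremal, and does the glassy phase of the tree survive?

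We answer this for two families of graphs $X$, each with a transitive group $G$.
\begin{enumerate}
\item[(P)] \emph{Products.} $X=T\times Z$ is the Cartesian product of $T$ with an infinite, connected, locally finite graph $Z$ that has a closed transitive unimodular group $G_Z$ of automorphisms. Any infinite Cayley graph $Z$ will do. We put $G=\operatorname{Aut}(T)\times G_Z$.
\item[(B)] \emph{Buildings.} $G$ is a split simple adjoint group of rank $r\geq2$ over a non-archimedean local field with residue field $\mathbb F_q$, and $K$ is its group of integral points. The set $X=G/K$ of special vertices of the building carries any $G$-invariant, connected, locally finite graph structure. For $G=\mathrm{PGL}_n$, $n\geq 3$, one can take the $1$-skeleton.
\end{enumerate}
The couplings $J_e>0$ are arbitrary, subject to $G$-invariance. Our main result reads as follows.

\begin{theorem}\label{main}
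In both cases there is $\beta_*\in(\beta_c,\infty)$ such that
\begin{enumerate}
\item $\mu_\beta$ is extremal for $\beta\leq\beta_*$,
\item $\mu_\beta=\frac12(\mu^+_\beta+\mu_\beta^-)$ for $\beta>\beta_*$.
\end{enumerate}
\end{theorem}

Thus the free state never has more than two extremal components. We emphasize that the threshold itself belongs to case (i), and that $Z$ need not be amenable. The tree shows that the hypotheses that $Z$ is infinite and that $r\geq 2$ cannot be dropped.

The transition at $\beta_*$ is of first order.

\begin{corollary}\label{jump}
There is an edge $xy$ with $\lim_{\beta\downarrow\beta_*}\mu_\beta(\sigma_x\sigma_y)>\mu_{\beta_*}(\sigma_x\sigma_y)$.
\end{corollary}

\subsection{Further results}
The threshold is characterized by the two-point function $\tau_\beta(x,y)=\mu_\beta(\sigma_x\sigma_y)$. In case (P) let $\rho(x,y)$ be half the distance between the projections of $x$ and $y$ to $T$. In case (B) let $\rho(x,y)$ be the half sum of positive roots evaluated at the vector-valued distance from $x$ to $y$. We consider the inequality
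\begin{equation}\label{KS}
\tau_\beta(x,y)\leq q^{-\rho(x,y)}\quad\text{for all}\quad x,y\in X,
\end{equation}
which on a tree is the Kesten--Stigum condition $\tanh\beta\leq q^{-1/2}$. We say that there is \emph{long range order} if $\inf_{x,y}\tau_\beta(x,y)>0$. On a tree every exponential rate of decay occurs at some temperature. In higher rank the rates slower than \eqref{KS} do not occur at all.

\begin{theorem}\label{dichotomy}
For every $\beta$, either \eqref{KS} holds or there is long range order.
\end{theorem}

The next two theorems describe the free state in the two regimes.

\begin{theorem}\label{extremal}
If \eqref{KS} holds, then $\mu_\beta$ is extremal.
\end{theorem}

\begin{theorem}\label{mixture}
If there is long range order at $\beta_0$, then $\mu_\beta=\frac12(\mu^+_\beta+\mu_\beta^-)$ for all $\beta>\beta_0$.
\end{theorem}

The number $\beta_*$ is the largest $\beta$ satisfying \eqref{KS}. The right hand side of \eqref{KS} is not square summable in $y$, and this is what makes the case $\beta=\beta_*$ delicate.

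\subsection{Related results}

\subsubsection{The Ising model on nonamenable graphs}
Hutchcroft proved that the transition at $\beta_c$ is continuous on products of trees \cite{Hut19}. He later showed that $\mu^+_\beta$ is continuous in $\beta$ on every nonamenable unimodular transitive graph \cite{Hut23}, a result that we use. In \cite[Section~5.3]{Hut23} he also showed that the free state is discontinuous in $\beta$ on certain Cayley graphs.

\subsubsection{Percolation}
The closest predecessors of Theorem~\ref{dichotomy} concern Bernoulli percolation. Schonmann \cite{Sch99} proved the analogue of \eqref{KS} along a copy of $T$ in $T\times\Z$, up to the uniqueness threshold. Hutchcroft and Pan \cite{HP24} treated $T\times Z$ for amenable $Z$ and identified the uniqueness threshold with the threshold for $\ell^2$-boundedness. From these works we take the use of embedded branching processes, and the idea that two independent clusters meet once they occupy more than the square root of a sphere. It is related to the backscattering principle of Lalley and Sellke \cite{LS97}.

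\subsubsection{Discrete subgroups}
For the growth indicator function of a discrete subgroup of a semisimple Lie group, Wolf \cite{Wol25} showed that an excess over $\rho$ is already visible on a cone spanned by at most two extremal rays of the Weyl chamber. Inequality \eqref{fold} below is a counterpart of this principle for the two-point function.

\subsection{Idea of the proofs and outline of the article}
Section~\ref{sec:prelim} collects known facts. In Section~\ref{sec:dich} we map into $X$ two trees glued along their leaves, and bound the correlation between the two roots from below. In a building this shows that the excess of $\tau_\beta$ over $q^{-\rho}$ cannot decrease under projection to a wall. Repeated projections converge to the origin, so there is no excess. For products we combine the same estimate with reflection positivity.

In Section~\ref{sec:ext} we reveal each spin with probability $t$. The averaged conditional covariance then has operator norm at most $1/t$. This norm is computed by the Harish-Chandra function, which exceeds $q^{-\rho}$ by a polynomial factor, and the resulting gain is enough to reach $\beta_*$.

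In Section~\ref{sec:mix} we compare the free and the plus state by means of the GHS inequality. Theorem~\ref{main} and Corollary~\ref{jump} are deduced in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $E$ for the edge set, $d$ for the graph distance, $B(x,s)$ for balls and $o$ for a base point, with $o=eK$ in case (B). The graph $X$ is nonamenable and $G$ is unimodular. Put $J_{\min}=\min_e J_e$, and in case (P) let $J_T$ be the coupling on the edges in the direction of $T$. The letters $c,C$ denote positive constants.

We root $T$ and write $|v|$ for the distance to the root. Every vertex has $q$ \emph{children}, its neighbours further from the root, where one neighbour of the root is ignored.

Kernels are regarded as operators on $\ell^2$, with norm $\|\cdot\|$ and positive semidefinite order $\preceq$. By unimodularity, $k\mapsto k(o,o)$ is a trace on the algebra of bounded $G$-invariant kernels \cite[Section~5]{AL07}. For real kernels in this algebra we therefore have
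\begin{equation}\label{trace}
k,k'\succeq0\quad\Longrightarrow\quad\sum_y k(o,y)k'(o,y)\geq0.
\end{equation}

\subsection{The Ising model and the random cluster model}
For couplings $I\colon E\to[0,\infty)$ let $\tau_I$ be the two-point function of the free Ising measure with weight $\exp\sum_{xy\in E}I_{xy}\sigma_x\sigma_y$. Let $\phi_I$ be the free random cluster measure on $\{0,1\}^E$ with cluster weight $2$ and edge parameters $p_e=1-e^{-2I_e}$. Then $\tau_I(x,y)=\phi_I(x\leftrightarrow y)$. The subscript $\beta$ stands for $I=\beta J$ and is often omitted. We use the FKG inequality, monotonicity, finite energy and the Edwards--Sokal coupling freely, see \cite{Gri06}. We also need the following results.

\begin{enumerate}[label=(I\arabic*)]
\item\label{GKS} (Griffiths) Correlations increase with $I$ and are continuous along increasing sequences of couplings. Moreover $\tau_I(x,z)\geq\tau_I(x,y)\tau_I(y,z)$, and $\tau_I(x,y)\geq\tanh I_{xy}$ for an edge $xy$.
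\item\label{GHS} (\cite{GHS70}) Consider a finite ferromagnet in which some spins may be fixed to $+1$. Let $f(A)$ be the mean of $\sigma_o$ given that $\sigma=+1$ on $A$. Then $f(A\cup\{y\})-f(A)$ is non-negative and decreasing in $A$.
\item\label{DSS} (\cite[Theorem~1.1 and Corollary~1.3]{DSS23}) Consider a finite ferromagnet with two-point function $\tau$, and condition any set of spins other than $\sigma_y$ to take arbitrary values. Then
\[
\E[\sigma_x\mid\sigma_y=1]-\E[\sigma_x\mid\sigma_y=-1]\leq2\tau(x,y),\qquad \Cov(\sigma_x,\sigma_y)\leq\tau(x,y).
\]
\item\label{Leb} (\cite{Leb74}) On a finite graph, $\partial_\beta\tau_\beta\leq\tau_\beta J\tau_\beta$ entry by entry, where $J$ is the matrix of couplings.
\item\label{sharp} (\cite{ABF87,DT16}) If $\beta<\beta_c$, then $\sum_y\tau_\beta(o,y)<\infty$.
\item\label{LS} (\cite[Theorem~4.1]{LS99}) If there is long range order at $\beta$, then $\phi_\beta$ has almost surely exactly one infinite cluster.
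\item\label{cont} (\cite{Hut23}) The magnetization $m^+(\beta)=\mu^+_\beta(\sigma_o)$ is continuous in $\beta$.
\end{enumerate}

Independence will come from the following observation.

\begin{lemma}\label{split}
Let $I_1,I_2,\dots$ be finitely supported couplings with $\sum_jI_j\leq I$. Then $\phi_I$ stochastically dominates the union of independent samples of the $\phi_{I_j}$.
\end{lemma}
\begin{proof}
It suffices to treat a finite family on a finite graph. Replace each edge $e$ by parallel edges with couplings $I_j(e)$ and take the random cluster measure of this multigraph. Declaring $e$ open when one of its copies is open gives a sample of $\phi_{\sum I_j}$. Given all other layers, the $j$-th layer is a random cluster model with couplings $I_j$ in which some vertices are identified. It therefore dominates $\phi_{I_j}$.
\end{proof}

The next lemma is essentially due to Grimmett and Piza \cite{GP97}.

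\begin{lemma}\label{steep}
For $0<\beta'<\beta$ there is $c>0$ such that $\tau_{\beta'}(x,y)\leq\tau_\beta(x,y)^{1+c}$ for all $x,y$.
\end{lemma}
\begin{proof}
We work in a finite connected subgraph and fix $\beta''\in(\beta',\beta)$. Let $H(\omega)$ be the least number of closed edges on a path from $x$ to $y$, and let $|\omega|$ be the number of open edges. The function $H$ is decreasing and vanishes on $\{x\leftrightarrow y\}$, while $|\omega|+H$ is increasing. For $\gamma\leq\beta''$ the FKG inequality gives
\[
\partial_\gamma\tau_\gamma(x,y)=\sum_e\frac{2J_e}{p_e}\Cov_\gamma(1_{x\leftrightarrow y},\omega_e)\geq2J_{\min}\,\tau_\gamma(x,y)\,\phi_{\beta''}(H).
\]
Put $\eta=\tanh((\beta-\beta'')J_{\min})$. By Lemma~\ref{split}, $\phi_\beta$ dominates the union of $\phi_{\beta''}$ and an independent Bernoulli percolation of density $\eta$. Hence $\tau_\beta(x,y)\geq\phi_{\beta''}(\eta^H)\geq\eta^{\phi_{\beta''}(H)}$. Integrating the differential inequality over $[\beta',\beta'']$ gives the claim with $c=2J_{\min}(\beta''-\beta')/\log(1/\eta)$.
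\end{proof}

\subsection{Buildings}\label{ss:build}
Consider case (B). We refer to \cite{Mac71} for the structure theory. Let $\Lambda\subset\mathfrak a\simeq\mathbb R^r$ be the coweight lattice, $\Lambda^+$ its dominant part, $W$ the Weyl group and $\rho$ the half sum of positive roots. The $G$-orbits of pairs of vertices are classified by the vector-valued distance $\kappa(x,y)\in\Lambda^+$, and $\rho(x,y)=\rho(\kappa(x,y))$. The map $\kappa$ is Lipschitz in each variable, and $|\kappa(x,y)|$ is comparable to $d(x,y)$. The sphere $\{y\colon\kappa(o,y)=\lambda\}$ has between $q^{2\rho(\lambda)}$ and $Cq^{2\rho(\lambda)}$ elements. We identify a symmetric invariant kernel $k$ with an even $W$-invariant function $k(\lambda)$ on $\Lambda$.

Let $\alpha$ be a simple root, so that $\rho(\alpha^\vee)=1$. The corresponding Levi subgroup has extended building $T\times\ker\alpha$, and its orbit through $o$ is
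\[
X_\alpha=\{(v,\zeta)\in T\times\ker\alpha\colon\tfrac12|v|\alpha^\vee+\zeta\in\Lambda\}\subset X.
\]
The Cartan decomposition of the Levi subgroup gives
\begin{equation}\label{wall}
\kappa\big((v,\zeta),(v',\zeta')\big)\in W\big(\tfrac12d(v,v')\alpha^\vee+\zeta'-\zeta\big).
\end{equation}

\begin{lemma}\label{norm}
Every non-negative symmetric invariant kernel $k$ satisfies
\[
c\sum_{\lambda\in\Lambda^+}k(\lambda)q^{\rho(\lambda)}(1+|\lambda|)\leq\|k\|\leq C\sum_{\lambda\in\Lambda^+}k(\lambda)q^{\rho(\lambda)}(1+|\lambda|)^C.
\]
The same holds for radial kernels on $T$, with $\Lambda^+=\Z_{\geq0}$ and $\rho(n)=n/2$.
\end{lemma}
\begin{proof}
By Herz's formula \cite{Her70}, $\|k\|=\sum_yk(o,y)q^{\rho(h(y))}$, where $h\colon X\to\Lambda$ is the horocycle projection given by the Iwasawa decomposition. The average of $q^{\rho\circ h}$ over the sphere of radius $\lambda$ is the Harish-Chandra function. It is at most $C(1+|\lambda|)^Cq^{-\rho(\lambda)}$ \cite{Mac71}, which gives the upper bound.

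On $X_\alpha$ we have $h(v,\zeta)=\frac12h_T(v)\alpha^\vee+\zeta$, where $h_T$ is the height function that vanishes at the root and increases towards an end of $T$. Write a dominant $\lambda$ as $\frac a2\alpha^\vee+\zeta$ with $a=\alpha(\lambda)$. For $0\leq j\leq a$ there are at least $q^j/2$ vertices $v$ with $|v|=a$ and $h_T(v)=a-2j$. So the sum of $q^{\rho\circ h}$ over the sphere is at least $\frac12(1+\alpha(\lambda))q^{\rho(\lambda)}$. Choose $\alpha$ with $\alpha(\lambda)$ maximal. The argument for $T$ is the same.
\end{proof}

\subsection{Reflection positivity on products}
Consider case (P). Define a kernel on $Z$ by $\tau^{(n)}(z,z')=\tau_\beta((u,z),(v,z'))$, where $d(u,v)=n$. Its diagonal entries have a common value $t_n$, and $t_{m+n}\geq t_mt_n$. We adapt the method of \cite{FSS76} to a single edge of $T$.

\begin{lemma}\label{RP}
For each finitely supported $f\colon Z\to\mathbb R$ there is a finite positive measure $\nu_f$ on $[0,1]$ with
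\[
\langle f,\tau^{(n)}f\rangle=\int w^n\,d\nu_f(w)\quad(n\geq0),\qquad\int(1-w)\,d\nu_f(w)\leq\frac{\|f\|^2}{2\beta J_T}.
\]
If $t_n\leq w_0^n$ for all $n$, where $w_0\leq q^{-1/2}$, then $\nu_f$ is supported in $[0,w_0]$ and has mass at most $C_\beta\|f\|^2$, where $C_\beta=2/(\beta J_T)$. In particular $0\preceq\tau^{(n)}\preceq C_\beta w_0^n$ in this case.
\end{lemma}
\begin{proof}
Put $a_n=\langle f,\tau^{(n)}f\rangle$ and $b=\beta J_T$. Let $(u_i)_{i\in\Z}$ be a geodesic in $T$ and let $\Sigma_i$ be the vector of spins over $u_i$. We argue in finite volumes $T'\times Z'$ and pass to the limit.

First let $T'$ be a ball around $u_0$. Given $\Sigma_0$, the sequences $(\Sigma_i)_{i\geq0}$ and $(\Sigma_{-i})_{i\geq0}$ are independent with the same law. So the matrix $(a_{i+j})_{i,j\geq0}$ is positive semidefinite. Next let $T'$ be a ball around the edge $u_{-1}u_0$. The system consists of two identical halves that interact through the positive definite kernel $e^{b\langle\Sigma_{-1},\Sigma_0\rangle}$. So $(a_{i+j+1})_{i,j\geq0}$ is positive semidefinite as well. By Stieltjes' theorem the $a_n$ are the moments of a measure $\nu_f$ on $[0,\infty)$. As they are bounded, $\nu_f$ is supported in $[0,1]$.

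In the second volume the pair $(\Sigma_{-1},\Sigma_0)$ has a weight of the form $e^{-b|\Sigma-\Sigma'|^2/2}\,V(\Sigma)V(\Sigma')$. The Fourier transform of a Gaussian is positive, so the function
\[
g\longmapsto\sum_{\Sigma,\Sigma'}e^{-b|\Sigma-\Sigma'-g|^2/2}\,V(\Sigma)V(\Sigma')
\]
is positive definite on $\mathbb R^{Z'}$ and hence maximal at $g=0$. This says that $\E e^{b\langle g,\Sigma_{-1}-\Sigma_0\rangle}\leq e^{b|g|^2/2}$. The second order term in the direction $f$ gives $2(a_0-a_1)\leq\|f\|^2/b$.

Finally, $\tau^{(n)}\succeq0$ implies that all entries of $\tau^{(n)}$ are at most $t_n$. If $t_n\leq w_0^n$, then $a_n=O(w_0^n)$, which locates the support. The bound on the mass follows from $1-w_0\geq1/4$.
\end{proof}

\section{The dichotomy for the two-point function}\label{sec:dich}

\subsection{Trees and diamonds}
Fix $\beta$ and an integer $b\geq2$, and let $\mathbb T$ be the rooted $b$-ary tree. The \emph{diamond} $\mathbb D_n$ consists of two copies of the levels $0,\dots,n$ of $\mathbb T$, identified along level $n$. Consider a family of maps $F\colon\mathbb S\to X$, where each domain $\mathbb S$ is $\mathbb T$ or a diamond. We call the family \emph{uniform} if the following holds with constants independent of $F$.
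\begin{enumerate}
\item There is $L$ such that $d(Fu,Fv)\leq L$ for adjacent $u,v$.
\item For every $s$ there is $R$ such that $d(Fu,Fv)\leq s$ implies $d(u,v)\leq R$.
\end{enumerate}
Cutting $\mathbb S$ at the levels divisible by $N$ divides it into trees of depth $N$, which we call \emph{blocks}. For $\mathbb S=\mathbb D_n$ we only do this when $N$ divides $n$.

\begin{lemma}\label{blocks}
Suppose that a uniform family satisfies $\tau_\beta(Fu,Fv)\geq\theta_0$ for adjacent $u,v$, and let $0<\theta<\theta_0$. Then there are $N$ and $s$ with the following property. For every $F$ in the family there are couplings $I_{\mathcal B}$, indexed by the blocks and supported within distance $s$ of $F(\mathcal B)$, such that
\[
\sum_{\mathcal B}I_{\mathcal B}\leq\beta J\qquad\text{and}\qquad\tau_{I_{\mathcal B}}(Fu,Fv)\geq\theta^N
\]
whenever $u$ is the root and $v$ is a leaf of $\mathcal B$.
\end{lemma}
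\begin{proof}
Fix $\theta_1\in(\theta,\theta_0)$ and let $J^x$ be the restriction of $J$ to the edges in $B(x,s)$. There are only finitely many orbits of pairs at distance at most $L$. By \ref{GKS} we can therefore choose $s\geq L$ and $\eta\in(0,1)$ such that
\[
\tau_{(1-\eta)\beta J^x}(x,y)\geq\theta_1\quad\text{whenever $d(x,y)\leq L$ and $\tau_\beta(x,y)\geq\theta_0$}.
\]
Choose an integer $R$ such that $B(Fu,s)$ and $B(Fv,s)$ are disjoint for $d(u,v)>R$. Let $M$ bound the size of the balls of radius $R$ in the domains. Call a vertex of a block \emph{inner} if its depth in the block lies strictly between $R$ and $N-R$, and set
\[
I_{\mathcal B}=(1-\eta)\beta\max_{u\in\mathcal B\text{ inner}}J^{Fu}+\frac{\eta\beta}{2M}\max_{u\in\mathcal B}J^{Fu}.
\]
Inner vertices of different blocks are more than $R$ apart, so the first terms have disjoint supports. An edge of $X$ lies in $B(Fu,s)$ for at most $M$ vertices $u$, and each $u$ lies in at most two blocks. Hence $\sum I_{\mathcal B}\leq\beta J$.

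Of the $N$ steps from the root of $\mathcal B$ to a leaf, all but at most $2R+1$ start at an inner vertex and have correlation at least $\theta_1$. By the second term of $I_{\mathcal B}$, the remaining steps have correlation at least some $c\in(0,1)$ that does not depend on $N$. By \ref{GKS} the correlation between root and leaf is at least $c^{2R+1}\theta_1^N$, which exceeds $\theta^N$ for large $N$.
\end{proof}

\begin{lemma}\label{moment}
Suppose that each edge of the rooted $D$-ary tree is open with probability at least $p$, and that the groups of edges joining distinct vertices to their children are independent. Then the root is connected to level $k$ with probability at least $p\big/\sum_{j=0}^k(Dp)^{-j}$.
\end{lemma}
\begin{proof}
After an independent thinning each edge is open with probability exactly $p$. The number $Y$ of vertices reached at level $k$ has mean $(Dp)^k$. At most $D^{2k-j}$ ordered pairs of vertices at level $k$ have their last common ancestor at level $j$. Each such pair is reached with probability at most $p^{2k-j-1}$. The claim follows from $\mathbb P(Y>0)\geq(\E Y)^2/\E Y^2$.
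\end{proof}

\begin{proposition}\label{diamond}
In the situation of Lemma~\ref{blocks}, let $x,x'$ be the images of the two roots of a diamond $\mathbb D_n$ with $N\mid n$. Then
\[
\tau_\beta(x,x')\geq\theta^{2N}\Big/\sum_{j=0}^{n/N}(b\theta^2)^{-jN}.
\]
\end{proposition}
\begin{proof}
Take independent samples of the $\phi_{I_{\mathcal B}}$. The vertices of $\mathbb T$ at levels divisible by $N$ form a $b^N$-ary tree. An edge of this tree determines the root and a leaf of one block in each half of the diamond. Declare the edge open if in both blocks the images of these two vertices are connected in the sample of that block. An open path to level $n/N$ forces $x\leftrightarrow x'$ in the union of the samples. Now apply Lemma~\ref{moment} with $p=\theta^{2N}$, and then Lemma~\ref{split}.
\end{proof}

\subsection{Proof of Theorem~\ref{dichotomy} for buildings}
Assume that there is no long range order. We first note that $\tau(\lambda)\to0$ as $\lambda\to\infty$. The subgroup $G^+$ generated by the root groups is cocompact in $G$, and $g\mapsto\tau(o,go)$ is a matrix coefficient of its unitary representation on $L^2(\mu_\beta)$. By the Howe--Moore theorem \cite{HM79} this coefficient has a limit at infinity, namely the squared norm of the $G^+$-invariant part of $\sigma_o$. Every vertex is at bounded distance from $G^+o$. By \ref{GKS}, a positive limit would therefore give long range order, and the limit zero gives $\tau(\lambda)\to0$.

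Applying \ref{GKS} in an apartment gives $\tau(\lambda+\lambda')\geq\tau(\lambda)\tau(\lambda')$. Hence
\[
\xi(\lambda)\coloneqq-\lim_{n\to\infty}\tfrac1n\log_q\tau(n\lambda)
\]
exists, satisfies $\tau(\lambda)\leq q^{-\xi(\lambda)}$, and extends to a $W$-invariant seminorm on $\mathfrak a$. Let $\pi_\alpha$ be the orthogonal projection onto $\ker\alpha$. We claim that for every simple root $\alpha$,
\begin{equation}\label{fold}
(\rho-\xi)(\lambda)\leq(\rho-\xi)(\pi_\alpha\lambda)\quad\text{for all}\quad\lambda\in\mathfrak a.
\end{equation}

Suppose first that $\lambda=\frac a2\alpha^\vee+\zeta$ lies in $\Lambda$, with $a=\alpha(\lambda)>0$ and $\zeta=\pi_\alpha\lambda\neq0$. Put $b=q^a$ and identify level $j$ of $\mathbb T$ with generation $aj$ of $T$. Map a vertex $v$ at level $j$ of $\mathbb D_n$ to
\[
(v,j\zeta)\ \text{ in the first half},\qquad(v,(2n-j)\zeta)\ \text{ in the second half}.
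\]
These points lie in $X_\alpha$ because $2\zeta=\lambda+s_\alpha\lambda\in\Lambda$. By \eqref{wall}, adjacent vertices have images in relative position $\lambda$ or $-s_\alpha\lambda$, so their correlation is $\tau(\lambda)$. If two images are at bounded distance, then so are their projections to $T$. If in addition they come from different halves, then both levels are within bounded distance of $n$, since $\zeta\neq0$. Thus the family is uniform.

The images of the two roots are in relative position $2n\zeta$. Apply Proposition~\ref{diamond} with any $\theta<\tau(\lambda)$. Since $\tau(2n\zeta)\to0$, we must have $b\theta^2\leq1$. It follows that $\tau(2n\zeta)\geq cn^{-1}(q^a\theta^2)^n$ for $N\mid n$, and so
\[
\xi(\zeta)\leq-\log_q\tau(\lambda)-a/2.
\]
Replacing $\lambda$ by its multiples gives $\xi(\zeta)\leq\xi(\lambda)-a/2$. As $\rho(\zeta)=\rho(\lambda)-a/2$, this is \eqref{fold}.

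Since $r\geq2$, the rays through such $\lambda$ are dense in the half-space $\{\alpha\geq0\}$, so \eqref{fold} holds there. If $\alpha(\lambda)<0$, then $(\rho-\xi)(\lambda)\leq(\rho-\xi)(s_\alpha\lambda)$ and $\pi_\alpha s_\alpha\lambda=\pi_\alpha\lambda$. This proves the claim.

Let $\Pi$ be the product of all the $\pi_\alpha$ in some order. It has norm less than $1$ because the walls meet only in $0$. Therefore $(\rho-\xi)(\lambda)\leq(\rho-\xi)(\Pi^m\lambda)\to0$ as $m\to\infty$. We conclude that $\xi\geq\rho$, which gives \eqref{KS}.\qed

\subsection{Proof of Theorem~\ref{dichotomy} for products}
By Lemma~\ref{RP} the entries of $\tau^{(n)}$ are at most $t_n$. So if \eqref{KS} fails, then $t_m>q^{-m/2}$ for some $m$. Choose a multiple $a$ of $m$ so large that $b=q^a$ and $\theta_0=t_a\tanh(\beta J_{\min})$ satisfy $b\theta_0^2>1$.

Identify level $j$ of $\mathbb T$ with generation $aj$ of $T$. For each geodesic $z_0,\dots,z_{2n}$ in $Z$, map a vertex $v$ at level $j$ of $\mathbb D_n$ to $(v,z_j)$ in the first half and to $(v,z_{2n-j})$ in the second half. This is a uniform family in which adjacent vertices have correlation at least $\theta_0$. Apply Proposition~\ref{diamond} with $\theta<\theta_0$ such that $b\theta^2>1$. It gives $\delta>0$ with $\tau^{(0)}(z,z')\geq\delta$ whenever $2N$ divides $d(z,z')$. By \ref{GKS} the same holds for all $z,z'$ after decreasing $\delta$.

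Now take $f=|A|^{-1}1_A$ for a finite set $A\subset Z$. Since $1-w^n\leq n(1-w)$, Lemma~\ref{RP} yields
\[
\langle f,\tau^{(n)}f\rangle\geq\delta-\frac n{2\beta J_T|A|}.
\]
As $Z$ is infinite, each $\tau^{(n)}$ has an entry of size at least $\delta/2$. By \ref{GKS} all of its entries are at least $\delta^3/2$. This is long range order.\qed

\section{Extremality}\label{sec:ext}

For $A\subset X$ write $\sigma_A=(\sigma_x)_{x\in A}$ and $M_A=\E[\sigma_o\mid\sigma_A]$, with expectations taken under $\mu_\beta$. The following lemma combines \ref{DSS} with the covariance comparison of Newman \cite{New80}.

\begin{lemma}\label{reveal}
For all $A,A'\subset X$,
\[
\E M_{A\cup A'}^2-\E M_A^2\leq\sum_{y\in A'}\tau(o,y)\,\E\Cov(\sigma_o,\sigma_y\mid\sigma_A).
\]
\end{lemma}
\begin{proof}
Work first in finite volume and condition on $\sigma_A$. By \ref{DSS}, the function $\sum_{y\in A'}\tau(o,y)\sigma_y-M_{A\cup A'}$ is increasing in the remaining spins. By FKG its conditional covariance with $\sigma_o$ is non-negative. Since $\Cov(\sigma_o,M_{A\cup A'}\mid\sigma_A)=\Var(M_{A\cup A'}\mid\sigma_A)$, the claim follows by taking expectations. For finite $A,A'$ it passes to infinite volume. Martingale convergence then removes the finiteness of $A$, and afterwards that of $A'$.
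\end{proof}

Let $A_t$ contain each vertex with probability $t\in(0,1]$, independently of the other vertices and of $\sigma$. Averaging also over $A_t$, we define
\[
Q(t)=\E M_{A_t}^2,\qquad k_t(x,y)=\E\Cov(\sigma_x,\sigma_y\mid\sigma_{A_t}),\qquad\Theta(t)=\sum_y\tau(o,y)k_t(o,y).
\]
Revealing the spins gradually is the idea of stochastic localization. See \cite{EM22} for the Gaussian version of the bound \eqref{opbound} below, and \cite{NSZ22} for an application of this idea to the free Ising state on trees.

The kernel $k_t$ is invariant and positive semidefinite. By FKG and \ref{DSS} it satisfies $0\leq k_t\leq\tau$ pointwise. The conditional mean minimizes the mean square error, so for finitely supported $f$,
\begin{equation}\label{opbound}
\langle f,k_tf\rangle\leq\E\Big(\sum_xf(x)\sigma_x-\frac1t\sum_{x\in A_t}f(x)\sigma_x\Big)^2=\frac{1-t}t\|f\|^2.
\end{equation}
Thus $\|k_t\|\leq1/t$. In case (P) we set $r=1$ from now on.

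\begin{proposition}\label{gain}
If \eqref{KS} holds, then $\Theta(t)\leq Ct^{-r/(r+1)}$. The constant is uniform for $\beta$ bounded away from $0$.
\end{proposition}
\begin{proof}
In case (B), the bound \eqref{KS} and the size of the spheres give
\begin{equation}\label{reduce}
\Theta(t)\leq C\sum_{\lambda\in\Lambda^+}k_t(\lambda)q^{\rho(\lambda)}.
\end{equation}
Each term of the sum lies in $[0,1]$. We bound the terms with $|\lambda|\leq R$ by $1$ and the others by Lemma~\ref{norm}. For $R\geq1$ this gives $\Theta(t)\leq CR^r+C/(tR)$, and we take $R=t^{-1/(r+1)}$.

In case (P) it suffices to prove \eqref{reduce} with $k_t$ on the right replaced by its restriction to one copy of $T$. Indeed, this restriction is radial, is at most $q^{-\rho}$ pointwise, and has norm at most $1/t$.

Let $P_n$ be the indicator kernel of distance $n$ on $T$. It is a polynomial in $P_1$, whose spectrum is $\{2\sqrt q\cos\varphi\colon\varphi\in\mathbb R\}$. We write $\widehat P_n(\varphi)$ for the value of this polynomial at $2\sqrt q\cos\varphi$. For $0\leq w<q^{-1/2}$ the kernel $g_w=\sum_nw^nP_n$ equals $(1-w^2)(1-wP_1+qw^2)^{-1}$, so that
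\[
\widehat g_w(\varphi)=\frac{1-w^2}{|1-w\sqrt q\,e^{i\varphi}|^2}.
\]
Fix $\gamma\in(0,1)$ and put $w_0=\gamma q^{-1/2}$. For $0\leq x\leq\gamma$ we have $\gamma-x\leq|1-xe^{i\varphi}|$, and hence $|1-\gamma e^{i\varphi}|\leq2|1-xe^{i\varphi}|$. Since $1-w_0^2\geq1/2$, it follows that $\widehat g_w\leq8\,\widehat g_{w_0}$ for $w\leq w_0$. By Lemma~\ref{RP},
\[
\sum_n\gamma^n\widehat P_n(\varphi)\langle f,\tau^{(n)}f\rangle=\int\widehat g_{\gamma w}(\varphi)\,d\nu_f(w)\leq8C_\beta\,\widehat g_{w_0}(\varphi)\|f\|^2
\]
for all $\varphi$ and $f$. The spectral theorem for $P_1$ turns this into
\[
\sum_n\gamma^nP_n\otimes\tau^{(n)}\preceq8C_\beta\;g_{w_0}\otimes1\quad\text{on}\quad\ell^2(T\times Z).
\]
The series converges in norm by Lemmas~\ref{norm} and~\ref{RP}. We pair both sides with $k_t$, using \eqref{trace}, and let $\gamma\uparrow1$. This gives \eqref{reduce}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extremal}]
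Put $\varepsilon=1/(r+1)$. We first show that
\begin{equation}\label{Qbound}
Q(t)\leq Ct^\varepsilon.
\end{equation}
Consider any $\beta'\in[\beta/2,\beta)$. It also satisfies \eqref{KS}. For $t\leq1/2$ the set $A_{2t}$ has the law of the union of $A_t$ and an independent set of density $t/(1-t)$. Lemma~\ref{reveal} and Proposition~\ref{gain} give
\[
Q_{\beta'}(2t)-Q_{\beta'}(t)\leq2t\,\Theta_{\beta'}(t)\leq Ct^\varepsilon
\]
with $C$ independent of $\beta'$.

Lemma~\ref{reveal} with $A=\emptyset$ gives $Q_{\beta'}(t)\leq t\sum_y\tau_{\beta'}(o,y)^2$. By Lemma~\ref{steep} the last sum is at most $\sum_y\tau_\beta(o,y)^{2+2c}$, and this is finite. In case (B) finiteness follows directly from \eqref{KS}. In case (P) we also use that $\sum_{z'}\tau^{(n)}(z,z')^2\leq C_\beta^2q^{-n}$ by Lemma~\ref{RP}. Hence $Q_{\beta'}(t)\to0$ as $t\to0$. Summing over dyadic scales proves \eqref{Qbound} at $\beta'$, with a constant independent of $\beta'$.

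Now $Q(t)$ is the supremum of $\E M^2_{A_t\cap D}$ over finite sets $D$. Each of these quantities is left-continuous in $\beta$ by \ref{GKS}. So \eqref{Qbound} holds at $\beta$ as well.

For finite $D$, Lemma~\ref{reveal} yields
\[
\E M_{X\setminus D}^2\leq\E M^2_{A_t\cup(X\setminus D)}\leq Q(t)+\sum_{y\notin D}\tau(o,y)k_t(o,y).
\]
Since $\Theta(t)<\infty$, the sum tends to zero as $D\uparrow X$. Letting $t\to0$ afterwards shows that $M_{X\setminus D}\to0$ in $L^2$. By transitivity the same holds with any vertex in place of $o$.

Finally let $f$ be a function of the spins in a finite set $U$ with $|f|\leq1$, and put $Y=\sum_{x\in U}\sigma_x$. Both $Y+f$ and $Y-f$ are increasing, and so are their conditional expectations given $\sigma_{X\setminus D}$. By FKG these have non-negative covariance, that is,
\[
\Var\E[f\mid\sigma_{X\setminus D}]\leq\Var\E[Y\mid\sigma_{X\setminus D}]\longrightarrow0.
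\]
Thus $\mu_\beta$ is tail trivial, and therefore extremal.
\end{proof}

\section{The case of long range order}\label{sec:mix}

In this section we assume that there is long range order at $\beta$. Put $\ell(x)=d(o,x)$ in case (P) and $\ell(x)=\rho(o,x)$ in case (B). The function $\ell$ is proper and Lipschitz. Let $D_n=\{\ell\leq n\}$, let $E_n$ be the set of edges with both endpoints in $D_n$, and let $\partial_n$ be the set of vertices of $D_n$ that have a neighbour outside $D_n$.

\begin{lemma}\label{escape}
For each $\varepsilon>0$ there is $s$ with the following property. For all $n$ and all $y\in\partial_n$, the event
\[
\mathcal E_y=\{B(y,s)\text{ meets an infinite cluster of }\omega\setminus E_n\}
\]
has $\phi_\beta$-probability at least $1-\varepsilon$.
\end{lemma}
\begin{proof}
Fix $0<\theta<\inf\tau$ and an integer $a\geq2$ such that $b=q^a$ satisfies $b\theta>1$. We construct a uniform family of maps $F_y\colon\mathbb T\to X$ that send the root to $y$ and level $j$ into $\{\ell\geq\ell(y)+j\}$.

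In case (P) write $y=(v,z)$. We send level $j$ to the points $(v',z)$, where $v'$ runs over the descendants of $v$ after $aj$ generations. In case (B) fix a simple root $\alpha$ and a dominant coweight $\lambda=\frac a2\alpha^\vee+\zeta$ with $\zeta\in\ker\alpha$. After applying an element of $K$ we have $y=(v,\zeta')\in X_\alpha$ with $\frac12|v|\alpha^\vee+\zeta'=\kappa(o,y)$. We send level $j$ to the points $(v',\zeta'+j\zeta)$ with $v'$ as before. By \eqref{wall} their vector-valued distance from $o$ is $\kappa(o,y)+j\lambda$, and $\rho(\lambda)\geq1$.

Apply Lemma~\ref{blocks} and take independent samples of the $\phi_{I_{\mathcal B}}$. There is $j_0$, independent of $n$ and $y\in\partial_n$, such that the couplings of all blocks beyond level $j_0$ vanish on $E_n$. Let $j\geq j_0$ be a multiple of $N$. By Lemma~\ref{moment} with $D=b^N$ and $p=\theta^N$, each of the $b^j$ vertices at level $j$ starts an infinite chain of connections through successive blocks with probability at least some $c>0$. These events are independent. Choose $j$ with $(1-c)^{b^j}\leq\varepsilon$ and $s=jL$, and apply Lemma~\ref{split}.
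\end{proof}

By \ref{LS} and finite energy, deleting finitely many edges from $\omega$ almost surely leaves exactly one infinite cluster. So, given the configuration off a finite edge set, the configuration on that set is a random cluster model with the induced boundary condition. In this boundary condition all vertices joined to infinity are wired together (see \cite[Section~4.4]{Gri06}, whose argument applies to any graph). In particular, such conditional expectations of increasing events are increasing.

Let $U=\{o\leftrightarrow\infty\}$ and $m^f(\beta)=\phi_\beta(U)$.

\begin{proposition}\label{magnet}
If $m^f$ is differentiable at $\beta$, then $m^f(\beta)\geq m^+(\beta)$.
\end{proposition}
\begin{proof}
Raising $\beta$ to $\beta+h$ on a finite edge set $S$ multiplies $\phi_\beta$ by a local density, and the resulting measure is dominated by $\phi_{\beta+h}$. Differentiating at $h=0$ and letting $S\uparrow E$ gives
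\begin{equation}\label{infl}
\sum_{e\in E}\Cov(1_U,\omega_e)\leq\frac{(m^f)'(\beta)}{2J_{\min}}<\infty.
\end{equation}

Fix $\varepsilon$ and $s$ as in Lemma~\ref{escape}, and let $n$ be large. For an edge set $\omega'$ and $A\subset\partial_n$, consider the Ising model on $(D_n,E_n)$ with the following constraints. Vertices connected in $\omega'$ have equal spins, and the spin is $+1$ on $A$ and on the infinite clusters of $\omega'$. Let $f_{\omega'}(A)$ be the mean of $\sigma_o$ in this model. By the Griffiths inequalities,
\[
f_{\omega'}(A)\geq f_\emptyset(A),\qquad f_\emptyset(\emptyset)=0,\qquad f_\emptyset(\partial_n)\geq m^+(\beta).
\]
From now on let $\omega'=\omega\setminus E_n$ and $A=\{y\in\partial_n\colon\mathcal E_y\text{ occurs}\}$. The Edwards--Sokal coupling gives $\E f_{\omega'}(\emptyset)=m^f(\beta)$.

Enumerate $\partial_n=\{y_1,y_2,\dots\}$. Adding the points of $A$ in this order and using \ref{GHS}, we find
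\[
f_\emptyset(A)\geq\sum_i1_{y_i\in A}\big(f_\emptyset(\{y_1,\dots,y_i\})-f_\emptyset(\{y_1,\dots,y_{i-1}\})\big).
\]
Hence $\E f_{\omega'}(A)\geq(1-\varepsilon)m^+(\beta)$. Applying \ref{GHS} to $f_{\omega'}$ then gives
\begin{equation}\label{compare}
(1-\varepsilon)m^+(\beta)-m^f(\beta)\leq\sum_{y\in\partial_n}\E\big[1_{\mathcal E_y}\big(f_{\omega'}(\{y\})-f_{\omega'}(\emptyset)\big)\big].
\end{equation}

Fix $y$. Let $S$ be the set of edges in $B(y,s)$, let $O$ be the event that all of them are open, and let $\mathcal G$ be generated by the edges outside $E_n\cup S$. Then $\phi_\beta(U\mid\mathcal G,O)=f_{\omega'\cup S}(\emptyset)$. This is always at least $f_{\omega'}(\emptyset)$, and on $\mathcal E_y$ it is at least $f_{\omega'}(\{y\})$. So the term of $y$ in \eqref{compare} is at most
\begin{align*}
\E\,\phi_\beta(U\mid\mathcal G,O)-\phi_\beta(U)&=\E\,\frac{\Cov(1_U,1_O\mid\mathcal G)}{\phi_\beta(O\mid\mathcal G)}\\
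&\leq C\Cov(1_U,1_O)\leq C\sum_{e\in S}\Cov(1_U,\omega_e),
\end{align*}
where $C$ depends only on $s$ and $\beta$. The first inequality uses finite energy and FKG, the latter both under the conditional measure and for the two conditional expectations. The second holds because $\sum_{e\in S}\omega_e-1_O$ is increasing.

When we sum over $y\in\partial_n$, each edge is counted a bounded number of times, and the edges that occur leave every finite set as $n\to\infty$. By \eqref{infl} the right hand side of \eqref{compare} tends to zero. It remains to let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mixture}]
There is long range order at every $\beta\geq\beta_0$. The function $m^f$ is increasing, so it is differentiable almost everywhere. By Proposition~\ref{magnet} we have $m^f\geq m^+$ almost everywhere on $(\beta_0,\infty)$. Approximating from the left and using \ref{cont}, we obtain this inequality everywhere on $(\beta_0,\infty)$.

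In the Edwards--Sokal coupling of $\mu_\beta$ and $\phi_\beta$, let $\nu^\pm$ be the law of $\sigma$ given that the infinite cluster has spin $\pm1$. Then $\mu_\beta=\frac12(\nu^++\nu^-)$ and $\nu^+(\sigma_x)=m^f(\beta)$. Recall that $\omega$ arises from $\sigma$ by using independent coins to open the edges whose endpoints agree. The spin of the infinite cluster is determined by the spins and coins outside any finite set. Conditioning on it therefore preserves the DLR equations, so $\nu^+$ is a Gibbs state. Thus $\nu^+$ is dominated by $\mu_\beta^+$ and has at least the same magnetization at every vertex. This forces $\nu^+=\mu^+_\beta$, and by symmetry $\nu^-=\mu_\beta^-$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\beta_*$ be the supremum of the $\beta$ that satisfy \eqref{KS}. It is finite, because $\tau_\beta(x,y)\to1$ for fixed $x,y$ as $\beta\to\infty$. By \ref{GKS}, the bound \eqref{KS} holds exactly for $\beta\leq\beta_*$. Theorem~\ref{extremal} gives (i), and Theorems~\ref{dichotomy} and~\ref{mixture} give (ii).

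It remains to show that $\beta_*>\beta_c$. Let $\beta_c/2\leq\beta<\beta_c$. In case (B), \ref{GKS} and \ref{sharp} give
\[
q^{2n\rho(\lambda)}\tau_\beta(\lambda)^n\leq\sum_y\tau_\beta(o,y)<\infty\quad\text{for all $n$ and $\lambda\in\Lambda^+$},
\]
so $\tau_\beta(\lambda)\leq q^{-2\rho(\lambda)}$. In case (P) the same argument gives $t_n\leq q^{-n}$, and Lemma~\ref{RP} then gives $\|\tau_\beta\|\leq C_\beta\sum_nq^{-n}\|P_n\|$. In both cases Lemma~\ref{norm} shows that $\|\tau_\beta\|\leq M$ with $M$ independent of $\beta$.

By \ref{Leb}, in every finite volume the function $1/\|\tau_\beta\|$ decreases at rate at most $\|J\|$. Hence $\tau_\beta$ is bounded on $\ell^2(X)$ for $\beta<\beta_c+1/(M\|J\|)$. This excludes long range order, so these $\beta$ satisfy \eqref{KS} by Theorem~\ref{dichotomy}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{jump}]
By Theorem~\ref{main}(ii) the limit is at least $\mu^+_{\beta_*}(\sigma_x\sigma_y)$, which is at least $\mu_{\beta_*}(\sigma_x\sigma_y)$. Suppose that the last two quantities agree for every edge. The free and wired random cluster measures at $\beta_*$ are stochastically ordered and then have the same marginals, so they coincide. The probability that a finite edge set is open equals $\prod p_e$ times the probability that the spins agree across each of its edges. Hence $(\sigma_x\sigma_y)_{xy\in E}$ has the same law under $\mu_{\beta_*}$ and $\mu_{\beta_*}^+$. This gives $\tau_{\beta_*}\geq m^+(\beta_*)^2>0$, contradicting \eqref{KS}.
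\end{proof}

\end{document}
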